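\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\newtheorem*{defin}{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\wt}{\widetilde}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sq}{\operatorname{Sq}}
\def\thesection{\S\arabic{section}}

\begin{document}

\title{Double points, stable homotopy and embeddings of parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove Hirsch's conjecture that closed parallelizable $n$-manifolds embed in Euclidean space of dimension about $3n/2$. There is no constant $C$ such that all of them embed, even topologically, in dimension $3n/2+C$. The obstruction is the stable homotopy class of the double points, taken modulo the contribution of the Whitney umbrella points. The examples are obtained by multiplying such a class by suitable nilpotent stable homotopy classes.
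\end{abstract}

\section{Introduction}

A closed stably parallelizable smooth $n$-manifold immerses in $\R^{n+1}$, and one may ask how many further dimensions are needed to remove the double points. A conjecture from the 1960s, attributed to M.~W.~Hirsch, says that half of $n$ is enough: every closed (stably) parallelizable $n$-manifold should embed in $\R^{\lceil 3n/2\rceil}$. We show that this is false, and that it remains false after adding any constant to the dimension of the target. For background on the embedding problem see \cite{Gi} and \cite{Sk}.

Embeddings in about this dimension are known to exist under strong connectivity assumptions \cite{Ha}, \cite{DS}. For example, homotopy $n$-spheres embed smoothly in $\R^{\lfloor 3n/2\rfloor+2}$. In the other direction, Hsiang and Szczarba \cite{HS} found parallelizable manifolds of dimension $2^{4q+1}-8q-2$, $q>1$, with no smooth embedding in codimension $8q$, and Hsiang \cite{Hs} excluded locally flat embeddings as well. These codimensions are logarithmic in the dimension, and we know of no published examples with faster growth. In dimensions $30$ and $62$ the Kervaire invariant gives further obstructions \cite{ACR}.

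Our point of view resembles that of Nagy, Sz\H{u}cs and Terpai \cite{NST}. They regard the strata of a singular map as stable homotopy classes and the incidence of two strata as a differential, and they control this differential through its compatibility with products. We consider two other strata, the double points and the Whitney umbrella points that bound them. If a framed manifold embeds, then its double point class is in the image of the corresponding differential. We construct a class outside this image from projective spaces, and then multiply it by nilpotent classes of two kinds. Those of the first kind lower the dimension of the manifold and leave the codimension unchanged. Those of the second kind ensure that the product comes from a manifold at all. The main work is to choose the factors so that the product stays outside the image of the differential (Proposition~\ref{prop:step}).

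\section{Notation and formulation of the result}\label{sec:notation}

Cohomology has $\Z_2$ coefficients. Pointed spaces are identified with their suspension spectra, so $\pi_n$ always means stable homotopy. We write $S$ for the sphere spectrum, $H$ for the mod $2$ Eilenberg--MacLane spectrum and $D$ for Spanier--Whitehead duality. A spectrum is \emph{$q$-connective} if its homotopy groups vanish below degree $q$.

We use genuine $C_2$-spectra \cite{LMS}. Let $\sigma$ be the sign representation and $a:S^0\to S^\sigma$ the inclusion; maps induced by $a$ are also denoted by $a$. For a $C_2$-spectrum $E$ we denote the homotopy orbits by $E_h$ and the geometric fixed points by $\Phi E$. Thus $\pi_nE_h=\pi_n^{C_2}(S^\infty_+\wedge E)$, where $S^\infty$ has the antipodal action. There are natural exact sequences
\begin{gather}
\pi_{n+1}\Phi E\xrightarrow{\ \partial\ }\pi_nE_h\longrightarrow\pi_n^{C_2}E\xrightarrow{\ \Phi\ }\pi_n\Phi E,\label{eq:iso}\\
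\pi_nE\xrightarrow{\ \pr\ }\pi_nE_h\xrightarrow{\ a\ }\pi_n(S^\sigma\wedge E)_h\longrightarrow\pi_{n-1}E.\label{eq:a}
\end{gather}
The \emph{norm} $NA$ of a spectrum $A$ is $A\wedge A$ with the swap action; it satisfies $\Phi NA=A$ \cite{HHR}. For $k\in\Z$ put
$$
R_kA=(S^{k\sigma}\wedge NA)_h,\qquad\text{so that}\qquad R_k(\Sigma A)=\Sigma R_{k+1}A .
$$
The spectrum $P_k=R_kS$ is the Thom spectrum of $k\lambda$, where $\lambda$ is the canonical line bundle over $\R P^\infty$. If $A$ is $q$-connective and $\pi_qA=\Z_2$, then $R_kA$ is $(k+2q)$-connective and $\pi_{k+2q}R_kA=\Z_2$. We call the nonzero element of this group the \emph{bottom class}.

\begin{theorem}\label{th:main}
Let $\ell\geq 7$. For every sufficiently large $e$ there is a closed simply connected stably parallelizable smooth manifold of dimension
$$
n=2^{e+2}+1-\ell
$$
that has no topological embedding in $\R^{n+k}$, where $k=2^{e+1}-3$.
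\end{theorem}

Here $n+k=\frac{3n}{2}+\frac{\ell-7}{2}$. If $M$ is stably parallelizable, then $M\times S^3$ is parallelizable and contains $M$. Taking $\ell=2C+16$ we obtain the following.

\begin{cor}
For every integer $C\geq0$ there are infinitely many even $n$ for which some closed simply connected parallelizable $n$-manifold has no topological embedding in $\R^{3n/2+C}$.
\end{cor}

\begin{rema}
The proof uses compactness arguments, and it gives no explicit bound for $e$ in terms of $\ell$. In particular it does not decide whether dimension $3n/2+o(n)$ is always sufficient.
\end{rema}

\section{Stable homotopy classes arising from double points}

\subsection{Double points and Whitney umbrellas}

Let $X$ be a space and $\Delta:X_+\to N(X_+)$ the diagonal. We regard ordinary spectra and their homotopy classes as equivariant ones with the trivial action. For $k\geq0$ the homomorphism $\Phi:\pi^{C_2}_*(S^{k\sigma}\wedge N(X_+))\to\pi_*X_+$ is split by $a^k\Delta$, so \eqref{eq:iso} identifies its kernel with $\pi_*R_k(X_+)$. Hence for $\alpha\in\pi_nX_+$ we can define
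$$
h(\alpha)=a^nN(\alpha)-\Delta\alpha\ \in\ \pi_nR_0(X_+).
$$
The diagonal also induces a homomorphism
$$
d:\pi_n(P_k\wedge X_+)\longrightarrow\pi_nR_k(X_+).
$$

The class $h(\alpha)$ is the stable Hopf invariant, written in the equivariant form used in \cite{CR}. Its geometric meaning, which the proofs will not need, is as follows. Represent $\alpha$ by a framed manifold $M\to X$. Then $a^kh(\alpha)$ is, up to sign, the class of the double point manifold of a framed immersion of $M$ in $\R^{n+k}$ \cite{KS}. In the metastable range a generic homotopy from this immersion to an embedding gives a cobordism from the double points to the manifold of Whitney umbrella points. The latter, with its kernel line bundle, represents an element of $\pi_n(P_k\wedge X_+)$. So $d$ is the differential, in the sense of \cite{NST}, that describes the incidence of these two strata. The next statement is a form of the deleted product obstruction \cite{Ha}.

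\begin{prop}\label{prop:embed}
If $\alpha\in\pi_nX_+$ is represented by a closed framed manifold $M\to X$, and $M$ embeds topologically in $\R^{n+k}$, then $a^kh(\alpha)\in\im d$.
\end{prop}

\begin{proof}
By naturality we may take $X=M$ and $\alpha=[M]$. If $F$ is an embedding, then $\varphi(x,y)=F(x)-F(y)$ is an equivariant map $M\times M\to(n+k)\sigma$ that vanishes only on the diagonal. Let $\mathcal N$ be a closed invariant tubular neighbourhood of the diagonal and $B=(M\times M)/\mathcal N$. The maps $z\mapsto(t\varphi(z),z)$, $t\in[0,\infty]$, form an equivariant null-homotopy of $a^{n+k}:B\to S^{(n+k)\sigma}\wedge B$. Therefore $a^{n+k}N(\alpha)$ comes from the diagonal, and so $a^kh(\alpha)=\Delta y$ for some $y\in\pi_n^{C_2}(S^{k\sigma}\wedge M_+)$. Since $\Phi\Delta$ is the identity, $\Phi y=0$. By \eqref{eq:iso} the class $y$ comes from $\pi_n(P_k\wedge M_+)$.
\end{proof}

For a spectrum $A$ we denote by $\varepsilon$ the evaluation map $\Omega^\infty A\to A$, and also its composition with the stably split projection $(\Omega^\infty A)_+\to\Omega^\infty A$. The following proposition supplies manifolds with prescribed double points. The identity in its proof is the one behind the Kahn--Priddy theorem \cite{KP}.

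\begin{prop}\label{prop:cover}
Let $X=\Omega^\infty A$. For every $\vartheta\in\pi_nR_0(X_+)$ there are $\alpha_1,\alpha_2\in\pi_nX_+$ such that $\varepsilon_*\vartheta=\varepsilon_*h(\alpha_1)-\varepsilon_*h(\alpha_2)$.
\end{prop}

\begin{proof}
The class $\vartheta$ is represented by a closed framed $n$-manifold $W$, a double cover $\wt W\to W$ with deck transformation $\tau$, and a map $g:\wt W\to X$. In other words $\vartheta=g_*\Gamma$, where $\Gamma\in\pi_nR_0(\wt W_+)$ is the class of the free $C_2$-manifold $\wt W$ mapped to $\wt W\times\wt W$ by $(\mathrm{id},\tau)$.

Let $\tr:W_+\to\wt W_+$ be the transfer. Then $\tr_*[W]=[\wt W]$, and $N(\tr)$ is the transfer of the equivariant covering $\wt W\times\wt W\to W\times W$. The preimage of the diagonal under this covering is the disjoint union of the diagonal and the graph of $\tau$. Hence $N(\tr)\Delta[W]=\Delta[\wt W]+\Gamma$, that is,
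$$
\Gamma=h([\wt W])-\tr_*h([W]).
$$
Let $\alpha_1$ be the class of $g$, and let $\alpha_2$ be the class of the map $W\to X$ adjoint to $\varepsilon\circ g\circ\tr$.
\end{proof}

To lift classes from $A$ to $\Omega^\infty A$ we use the second stage of the Goodwillie tower of $\Sigma^\infty\Omega^\infty$.

\begin{fact}[\cite{Go}, \cite{AK}]\label{fact:tower}
Let $A$ be $q$-connective, $q\geq1$, and let $CA$ be the cofibre of $\varepsilon:\Omega^\infty A\to A$. There is a natural map $CA\to\Sigma R_0A$ with $(3q+1)$-connective fibre. In particular $CA$ is $(2q+1)$-connective.
\end{fact}

\subsection{Classes constructed from projective spaces}

Put
$$
Z_1=MU\wedge\Sigma P_{-1}\wedge\Sigma^{-1}P_1,\qquad Z=Z_1\wedge Z_1 .
$$
These are $0$-connective $MU$-modules with $\pi_0=\Z_2$. Their homotopy groups are finite $2$-groups, because this holds for the integral homology groups of $P_1$. The two classes constructed below are modelled on known torsion classes in Real cobordism \cite{HK} and in the norm of $H$ \cite{MSZ}. It is essential for us to have them in $Z$ rather than in $H$.

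\medskip\noindent
{\bf Example 1.} Let $m=2^e-1$, $e\geq1$, and $M=\R P^{m+1}$. Replace the diagonal in $M\times M$ by its normal sphere bundle, and let $\wt W$ be the double of the resulting manifold with boundary. The swap acts freely on $\wt W$, preserving each half; let $W$ be the quotient. There are two equivariant maps $p,p':\wt W\to M\times M$. The map $p$ is the blow-down on both halves. The map $p'$ is the blow-down on the first half and the blow-down followed by the swap on the second. It is continuous because the common boundary goes to the diagonal.

The tangent bundle of $\wt W$ is stably and equivariantly isomorphic to $p^*T(M\times M)$. Let $\nu=(m+1)-TM=(m+2)(1-\lambda)$. The Pontryagin--Thom construction applied to $(p,p')$ gives an element of $\pi_{m+1}R_{-m-1}(M^\nu\wedge M_+)$. Since $(m+1)(1-\lambda)$ is complex, there is a map of Thom spectra $M^\nu\to MU\wedge\Sigma P_{-1}$. Together with the zero section $M_+\to P_1$ it takes our element to a class
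$$
\zeta_e\in\pi_{m+1}R_{-m-1}(\Sigma Z_1)=\pi_mR_{-m}Z_1 .
$$

\begin{claim}\label{claim:zeta}
$a^{2m}\zeta_e$ is the bottom class of $R_mZ_1$.
\end{claim}

\begin{proof}
Let $u\in H^1(W)$ classify the double cover, and let $\eta$ and $\eta'$ be the plane bundles over $W$ induced from $\lambda\times\lambda$ by $p$ and $p'$. The lowest cohomology class of $R_mZ_1$ takes the value $\langle u^{2m}w_2(\eta'),[W]\rangle$ on $a^{2m}\zeta_e$. The same number for $\eta$ is zero, since $u$ and $\eta$ are pulled back by the map folding $W$ onto one half.

Both bundles consist of the same two halves. Over the common boundary $\mathbb P(TM)$ these restrict to $\lambda\oplus(\lambda\otimes\sigma)$, where $\sigma$ now denotes the line bundle of the double cover. They are glued by the identity for $\eta$ and by $1\oplus(-1)$ for $\eta'$. So the difference of the two numbers is the corresponding number of the mapping torus $\mathbb P(TM)\times S^1$. There $w_2=x(x+u+v)$, with $x=w_1(\lambda)$ and $v$ the generator of $H^1(S^1)$. We get
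$$
\langle u^{2m}x,[\mathbb P(TM)]\rangle=\langle \overline w_m(M)\,x,[M]\rangle=1,
$$
because $\overline w(M)=(1+x)^{-m-2}=(1+x)^m$.
\end{proof}

\noindent
{\bf Example 2.} The next class is a fibre product of $\zeta_e$ and $\zeta_{e+1}$ over a projective space.

\begin{claim}\label{claim:theta}
Let $s=3\cdot2^e-1$. There is a class $\theta\in\pi_sR_{2^e+1}Z$ whose image in $\pi_sR_sZ$ is the bottom class.
\end{claim}

\begin{proof}
Let $m=2^e-1$ and $m'=2^{e+1}-1$, and let $B$ be the unit sphere in $(2m'+1)\sigma$. The cofibre of $B_+\to S^0$ is $S^{(2m'+1)\sigma}$. By connectivity, $\zeta_e$ and $\zeta_{e+1}$ therefore lift to classes
$$
\zeta\in\pi_m^{C_2}(B_+\wedge S^{-m\sigma}\wedge NZ_1),\qquad
\zeta'\in\pi_{m'}^{C_2}(B_+\wedge S^{-m'\sigma}\wedge NZ_1).
$$
Atiyah duality gives $D(B_+)=S^{1-(2m'+1)\sigma}\wedge B_+$, so $\zeta'$ corresponds to an equivariant map
$$
\omega:B_+\wedge S^{m'+1}\longrightarrow S^{(m'+1)\sigma}\wedge NZ_1 .
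$$
Restriction to an orbit of $B$ is dual to collapsing $B$ onto its top equivariant cell. Hence the restriction of $\omega$ to a point is an element of $\pi_0(Z_1\wedge Z_1)$ that projects to $a^{2m'}\zeta_{e+1}$. It is nonzero by Claim~\ref{claim:zeta}.

Multiply $\zeta$ by $\omega$, using the diagonal of $B$, and then include $B$ in $S^\infty$. The result is a class $\theta\in\pi_{m+m'+1}R_{m'+1-m}Z=\pi_sR_{2^e+1}Z$. By Claim~\ref{claim:zeta}, $a^{2m}\zeta$ is the projection of the nonzero element of $\pi_0(Z_1\wedge Z_1)$. So $a^{2m}\theta$ is the projection of the product of two such elements, which is the bottom class.
\end{proof}

\section{The differential}

The homomorphism $d$ is defined only for spaces. We now bound its image by that of a homomorphism defined for all spectra.

Let $C_2$ act trivially on $\R P^\infty$, and consider the $C_2$-spectrum
$$
T_k=\Sigma(\R P^\infty)^{k\lambda-\lambda\otimes\sigma},\qquad k\in\Z .
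$$
The sphere bundle of $\lambda\otimes\sigma$ is $S^\infty$ with the antipodal action, and over it $\lambda\cong\sigma$. This gives a cofibre sequence
\begin{equation}\label{eq:T}
P_k\xrightarrow{\ t\ }S^\infty_+\wedge S^{k\sigma}\xrightarrow{\ i\ }T_k ,
\end{equation}
where $P_k$ has the trivial action and $t$ is the transfer. Non-equivariantly $i$ is the inclusion of the bottom cell in $\Sigma P_{k-1}$, so $t$ has even degree on the bottom cell of $P_k$. For a spectrum $B$ with trivial action the composition
\begin{equation}\label{eq:Adams}
\pi_n(P_k\wedge B)\longrightarrow\pi_n^{C_2}(P_k\wedge B)\xrightarrow{\ t_*\ }\pi_n^{C_2}(S^\infty_+\wedge S^{k\sigma}\wedge B)
\end{equation}
is the Adams isomorphism \cite[II.7]{LMS}. Since $\Phi T_k=\Sigma P_k$, for every spectrum $A$ we have natural homomorphisms
$$
\pi_n(P_k\wedge A)\xrightarrow{\ \partial\ }\pi_n(T_k\wedge NA)_h\xleftarrow{\ i_*\ }\pi_nR_kA .
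$$

\begin{lemma}\label{lem:partial}
Let $\xi\in\pi_nR_kA$. Then $i_*\xi\in\im\partial$ if and only if $\xi$ is in the image of $t_*:\pi_n^{C_2}(P_k\wedge NA)\to\pi_nR_kA$. This holds whenever $\xi\in\varepsilon_*(\im d)$.
\end{lemma}

\begin{proof}
By \eqref{eq:iso} and \eqref{eq:T}, both conditions say that $\xi$ maps to zero in $\pi_n^{C_2}(T_k\wedge NA)$. For the last statement use the surjectivity of \eqref{eq:Adams} for $B=(\Omega^\infty A)_+$, and apply $N(\varepsilon)\circ\Delta$.
\end{proof}

\begin{lemma}\label{lem:bottom}
Let $A$ be $q$-connective with $\pi_qA=\Z_2$, where $q\geq1$. Let $k\geq0$ and suppose that $\binom{k+2q+1}{q}$ is even. Then
$$
\partial:\pi_{k+2q}(P_k\wedge A)\longrightarrow\pi_{k+2q}(T_k\wedge NA)_h=\Z_2
$$
is zero.
\end{lemma}

\begin{proof}
Put $n=k+2q$ and $X=\Omega^\infty A$. The target is generated by $i_*\xi$, where $\xi$ is the bottom class of $R_kA$. Suppose that $\partial\neq0$. Then $\xi=t_*y$ for some $y\in\pi_n^{C_2}(P_k\wedge NA)$. By Fact~\ref{fact:tower} we have $\Phi y=\varepsilon_*v$ with $v\in\pi_n(P_k\wedge X_+)$. The difference $y-N(\varepsilon)\Delta v$ comes from $\pi_n(P_k\wedge NA)_h$. This group is a quotient of $\pi_kP_k\otimes\pi_qA\otimes\pi_qA$, and $t_*$ annihilates it because $t$ has even degree on the bottom cell. Hence $\xi=\varepsilon_*d(v')$ for some $v'\in\pi_n(P_k\wedge X_+)$.

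Let $u^j$, $j\geq k$, be the basis of $H^*P_k$. Let $x\in H^qX$ come from the nonzero element of $H^qA$, and put $s=k+q$. By the definition of the Steenrod squares, the nonzero element of $H^nR_kA$ pulls back to
$$
\sum_{j=0}^q u^{s-j}\otimes\Sq^jx\ \in\ H^n(P_k\wedge X_+),
$$
and this class must be nonzero on $v'$. On a stable homotopy class, $u^{s-j}\otimes\Sq^jx$ takes the same value as $\chi(\Sq^j)u^{s-j}\otimes x$, where $\chi$ is the conjugation of the Steenrod algebra. Duality of stunted projective spaces gives
$$
\chi(\Sq^j)u^{s-j}=\binom{-s-1}{j}u^s=\binom{s+j}{j}u^s .
$$
So the value on $v'$ is a multiple of $\sum_{j=0}^q\binom{s+j}{j}=\binom{s+q+1}{q}$, which is even. This is a contradiction.
\end{proof}

\section{Products with nilpotent classes}

\subsection{The effect of a nilpotent map}

\begin{lemma}\label{lem:fibre}
Let $F\to A\to B$ be a cofibre sequence and $E$ a $C_2$-spectrum. Suppose that $\xi\in\pi_n(E\wedge NA)_h$ maps to zero in $\pi_n(E\wedge NB)_h$.
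\begin{enumerate}[a)]
\item The class $a\xi$ comes from $\pi_n(S^\sigma\wedge E\wedge NF)_h$.
\item If this last group is zero, then $\xi$ is in the image of the composition
$$
\pi_n(E\wedge F\wedge A)\longrightarrow\pi_n(E\wedge A\wedge A)\xrightarrow{\ \pr\ }\pi_n(E\wedge NA)_h .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre $K$ of $NA\to NB$ is the double mapping cylinder of the diagram $F\wedge A\leftarrow F\wedge F\to A\wedge F$, with the involution that reflects the cylinder. Collapsing its middle or its two ends gives cofibre sequences
\begin{equation}\label{eq:K}
NF\to K\to C_{2+}\wedge F\wedge B,\qquad C_{2+}\wedge F\wedge A\to K\to S^\sigma\wedge NF .
\end{equation}
Lift $\xi$ to $(E\wedge K)_h$. Part $a)$ follows from the first sequence, since $a$ is null on induced spectra. Part $b)$ follows from the second.
\end{proof}

\begin{lemma}\label{lem:nil}
Let $f:A\to A'$ be a map of spectra.
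\begin{enumerate}[a)]
\item If $f\wedge f$ is null, then $f_*(\pi_nR_kA)\subset a(\pi_nR_{k-1}A')$.
\item Suppose that $A$ is $q$-connective and that $f$ is a composition of more than $n-4q$ maps, each with null fourth smash power. Then $f_*$ vanishes on $\pi_nR_0R_0A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $a)$ follows from the naturality of \eqref{eq:a}. For $b)$, note that $R_0R_0A$ is the homotopy orbit spectrum of $A^{\wedge4}$ under $G=C_2\wr C_2$. Filter it by the skeleta of $BG$. Every element of $\pi_n$ comes from the skeleton of dimension $n-4q$. The filtration quotients are wedges of suspensions of $A^{\wedge4}$, so each of the given maps lowers the filtration by at least one.
\end{proof}

\subsection{Nilpotent maps that preserve the obstruction}

Let $Q_j$ be the Milnor primitives in the Steenrod algebra.

\begin{defin}
A spectrum $U$ is \emph{thin} if it is bounded below, its homotopy groups are finite $2$-groups, and there are integers $p$ and $J$ such that $Q_{j_1}\cdots Q_{j_p}$ acts trivially on $H^*U$ whenever all $j_i\geq J$. A $C_2$-spectrum $E$ is \emph{thin} if its underlying spectrum and $E_h$ are both thin.
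\end{defin}

Thinness is preserved by suspensions and cofibre sequences, and hence by smash products with finite spectra or finite $C_2$-spectra. For integers $k$ and $b$ put
$$
E_{k,b}=\Sigma^{-k-2b}\,T_k\wedge N(\Sigma^bZ).
$$
In Appendix 1 we check that $P_j\wedge Z$ and $E_{k,b}$ are thin. In Appendix 2 we prove the following.

\begin{prop}\label{prop:step}
Let $E$ be a thin $C_2$-spectrum, $U$ a thin spectrum and $p\in\{1,2\}$. There are maps of finite spectra $S\xrightarrow{f}Y\xrightarrow{g}Y'$ such that
\begin{enumerate}[a)]
\item $f^{\wedge(p+1)}$ is null;
\item the kernel of $(gf)_*:\pi_0E_h\to\pi_0(E\wedge NY')_h$ is annihilated by $a$ if $p=1$, and is zero if $p=2$;
\item the image of $g_*:\pi_0(U\wedge Y)\to\pi_0(U\wedge Y')$ is $(gf)_*\pi_0U$.
\end{enumerate}
\end{prop}

The spectrum $Y$ will be used to construct manifolds, and $Y'$ to test them. Part $b)$ keeps the obstruction nonzero, and part $c)$ prevents the image of the differential from growing.

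Fix $\ell$. For a finite spectrum $Y$ and $j\geq0$ define the finite groups
$$
K_j(Y)=\pi_\ell(S^{j\sigma}\wedge E_{-3,\,2-\ell}\wedge NY)_h,\qquad
L_j(Y)=\pi_{-1}(P_{-1-j}\wedge Z\wedge Y).
$$
The map $a$ induces homomorphisms $K_j\to K_{j+1}$ and $L_{j+1}\to L_j$.

\begin{lemma}\label{lem:iterate}
There are integers $w\geq0$ and $\delta\geq\ell$, and maps of finite spectra
$$
f_i:S\to Y_i\quad(1\leq i\leq\ell+r,\ \ r=3\ell+4w),\qquad g:Y=\textstyle\bigwedge_iY_i\to Y',
$$
such that the following hold for $f=\bigwedge_if_i$.
\begin{enumerate}[a)]
\item The map $f_i^{\wedge2}$ is null for $i\leq\ell$, and $f_i^{\wedge3}$ is null for $i>\ell$. The spectrum $Y_1\wedge\dots\wedge Y_\ell$ is $(-w)$-connective.
\item The kernel of $(gf)_*:K_0(S)\to K_0(Y')$ is annihilated by $a^\ell$.
\item If $j\geq\delta$ and $z\in L_j(Y)$, then there is $z_0\in L_j(S)$ such that $g_*z-(gf)_*z_0$ maps to zero in $L_\ell(Y')$.
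\end{enumerate}
\end{lemma}

\begin{proof}
Since $L_\ell(S)$ is finite, we can choose $\delta$ so that the image of $L_j(S)\to L_\ell(S)$ is the same for all $j\geq\delta$. We construct maps $S\xrightarrow{f_i}Y_i\xrightarrow{g_i}Y_i'$ by induction. Write $Y_{<i}$ and $Y'_{<i}$ for the smash products of the spectra already constructed. At the $i$th step apply Proposition~\ref{prop:step} to
$$
E=\Sigma^{-\ell}S^{\max(\ell-i,0)\sigma}\wedge E_{-3,\,2-\ell}\wedge NY'_{<i},\qquad
U=\Sigma P_{-1-\delta}\wedge Z\wedge Y_{<i}.
$$
Use $p=1$ in the first $\ell$ steps, then choose $w$ as in $a)$, and use $p=2$ in the next $r$ steps. Put $Y'=\bigwedge_iY_i'$ and $g=\bigwedge_ig_i$.

Suppose that $\xi\in K_0(S)$ dies in $K_0(Y')$. The last $r$ steps are injective, so $\xi$ already dies in $K_0(Y'_{<\ell+1})$. Going back through the first $\ell$ steps, $a^j\xi$ dies in $K_j(Y'_{<\ell+1-j})$ for $j=1,\dots,\ell$. The case $j=\ell$ is $b)$.

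By Proposition~\ref{prop:step}\,$c)$ and induction on $i$, the image of $L_\delta(Y_{<i})\to L_\delta(Y'_{<i})$ is the image of $L_\delta(S)$. Together with the choice of $\delta$ this gives $c)$.
\end{proof}

\section{Construction of the manifolds}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take the data of Lemma~\ref{lem:iterate}, and choose $w'\geq0$ so that $Y$ and $Y'$ are $(-w')$-connective. These choices depend only on $\ell$. Now let $e$ be large and put
$$
s=3\cdot2^e-1,\qquad b=2^e+2-\ell,\qquad k=2^{e+1}-3,
$$
so that
$$
n=s+b=k+2b+\ell .
$$
Consider the maps of spectra
$$
A_0=\Sigma^bZ\ \longrightarrow\ A_1=A_0\wedge Y_1\wedge\dots\wedge Y_\ell\ \longrightarrow\ A=A_0\wedge Y\ \xrightarrow{\ g\ }\ A'=A_0\wedge Y'.
$$
The class $\theta$ of Claim~\ref{claim:theta} lies in $\pi_sR_{2^e+1}Z=\pi_nR_{\ell-1}A_0$. Put
$$
\xi=a^{k-\ell+1}\theta\in\pi_nR_kA_0 .
$$
Then $a^\ell\xi$ is the bottom class of $R_{k+\ell}A_0$, and consequently
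\begin{equation}\label{eq:nonzero}
a^\ell i_*\xi\neq0 .
\end{equation}

\medskip\noindent
{\bf Step 1:} \emph{$f_*\xi=a^k\varepsilon_*\vartheta$ for some $\vartheta\in\pi_nR_0(X_+)$, where $X=\Omega^\infty A$.}

Applying Lemma~\ref{lem:nil}\,$a)$ to each of $f_1,\dots,f_\ell$, we find $\theta_1\in\pi_nR_{-1}A_1$ such that $a^\ell\theta_1$ is the image of $\theta$. Let $\theta_2\in\pi_nR_{-1}A$ be the image of $\theta_1$. Then $a^{k+1}\theta_2=f_*\xi$.

The maps $A_1\to CA_1\to\Sigma R_0A_1$ of Fact~\ref{fact:tower} take $\theta_1$ to an element of
$$
\pi_nR_{-1}(\Sigma R_0A_1)=\pi_{n-1}R_0R_0A_1 .
$$
The spectrum $A_1$ is $(b-w)$-connective, and $n-1-4(b-w)=3\ell+4w-8<r$. The map $A_1\to A$ is a composition of $r$ maps with null fourth smash power. By Lemma~\ref{lem:nil}\,$b)$ and naturality, $\theta_2$ maps to zero in $\pi_nR_{-1}(\Sigma R_0A)$.

By Fact~\ref{fact:tower} the fibre of $R_{-1}(CA)\to R_{-1}(\Sigma R_0A)$ is $(5(b-w')+1)$-connective, and $5(b-w')\geq n$ for large $e$. So $\theta_2$ already maps to zero in $\pi_nR_{-1}(CA)$. By Lemma~\ref{lem:fibre}\,$a)$ the class $a\theta_2$ comes from $\pi_nR_0X$, and hence from $\pi_nR_0(X_+)$.

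\medskip\noindent
{\bf Step 2:} \emph{the kernel of $(gf)_*:\pi_n(T_k\wedge NA_0)_h\to\pi_n(T_k\wedge NA')_h$ is annihilated by $a^\ell$.}

This is the statement of Lemma~\ref{lem:iterate}\,$b)$ with $E_{k,b}$ in place of $E_{-3,\,2-\ell}$, and we reduce it to that statement by James periodicity. The spectrum $E_{k,b}$ is the smash product of $NZ$ and the Thom spectrum of the $0$-dimensional virtual bundle
$$
k(\lambda-1)+b(\sigma-1)+1-\lambda\otimes\sigma
$$
over $\R P^\infty$. The groups $\pi_\ell(S^{j\sigma}\wedge E_{k,b}\wedge NB)_h$, for $j\geq0$ and $B=S$ or $Y'$, do not change if $\R P^\infty$ and $S^\infty$ are replaced by $\R P^c$ and $S^c$, where $c=\ell+2w'+1$. Equivariant bundles over $\R P^c\times S^c$ are the same as bundles over $\R P^c\times\R P^c$. In $KO(\R P^c\times\R P^c)$ the orders of $\lambda-1$ and $\sigma-1$ are powers of $2$ independent of $e$. Since $k\equiv-3$ and $b\equiv2-\ell$ modulo $2^e$, for large $e$ these groups are isomorphic to the groups $K_j(B)$, compatibly with $a$ and with $gf$.

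\medskip\noindent
{\bf Step 3:} \emph{$i_*f_*\xi$ is not in the image of $\partial:\pi_n(P_k\wedge A)\to\pi_n(T_k\wedge NA)_h$.}

Suppose that $i_*f_*\xi=\partial z$. The bundle $(s+1)\lambda$ is complex and $Z$ is an $MU$-module. So there are Thom isomorphisms
$$
\pi_n(P_{s-j}\wedge A_0\wedge B)\cong L_j(B),
$$
natural in $j$ and in the finite spectrum $B$. For large $e$ we have $s-k=2^e+2\geq\delta$. By Lemma~\ref{lem:iterate}\,$c)$ there is $z_0\in\pi_n(P_k\wedge A_0)$ such that $z'=g_*z-(gf)_*z_0$ maps to zero in $\pi_n(P_{s-\ell}\wedge A')$.

Thus $z'$ comes from $\pi_n(P\wedge A')$, where $P$ is the $(s-\ell-1)$-skeleton of $P_k$. By duality, $z'$ is the image of an element of $\pi_n(P_k\wedge F)$ under a map from $F=\Sigma^nDP$ to $A'$. The spectrum $F$ is $(b+\ell+1)$-connective, so $\pi_n(T_k\wedge NF)_h=0$. By naturality $\partial z'=0$, and therefore
$$
(gf)_*(i_*\xi-\partial z_0)=0 .
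$$
By Step 2 we get $a^\ell i_*\xi=a^\ell\partial z_0$.

Since $S^{\ell\sigma}\wedge NA_0=\Sigma^{-\ell}N(\Sigma^\ell A_0)$, the composition $a^\ell\partial$ is the homomorphism of Lemma~\ref{lem:bottom} for the spectrum $\Sigma^\ell A_0$, with $q=b+\ell=2^e+2$. The binomial coefficient
$$
\binom{k+2q+1}{q}=\binom{2^{e+2}+2}{2^e+2}
$$
is even by Lucas' theorem. Hence $a^\ell\partial z_0=0$, contradicting \eqref{eq:nonzero}.

\medskip\noindent
{\bf Step 4:} \emph{conclusion.}

By Step 1 and Proposition~\ref{prop:cover} there are $\alpha_1,\alpha_2\in\pi_nX_+$ with
$$
f_*\xi=\varepsilon_*a^kh(\alpha_1)-\varepsilon_*a^kh(\alpha_2).
$$
By Step 3 and Lemma~\ref{lem:partial}, for one of them, say $\alpha$, we have $a^kh(\alpha)\notin\im d$. By Proposition~\ref{prop:embed} no framed manifold representing $\alpha$ embeds topologically in $\R^{n+k}$. The space $X$ is simply connected, so framed surgery gives a simply connected representative.
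\end{proof}

\section*{Appendix 1: thin spectra}

\begin{lemma}
The spectra $P_j\wedge Z$ and the $C_2$-spectra $E_{k,b}$ are thin.
\end{lemma}

\begin{proof}
All the spectra in question are bounded below, and their homotopy groups are finite $2$-groups because those of $Z$ are. It remains to check the condition on the $Q_j$.

Consider a Thom spectrum over $BU^c\times(\R P^\infty)^r$ whose virtual bundle is the sum of a complex virtual bundle and an integral combination $\sum n_\mu\mu$ of real line bundles. After a suspension we may assume that all the $\mu$ are nontrivial. Sending the Thom class to $\prod w_1(\mu)^{n_\mu}$ embeds its cohomology in $H^*(BU^c)\otimes\Z_2(x_1,\dots,x_r)$. The derivation $Q_j$ annihilates Chern classes and Thom classes of complex bundles, so it acts here as
$$
\sum_{i=1}^r x_i^{2^{j+1}}\frac{\partial}{\partial x_i}.
$$
The partial derivatives commute with each other and with the coefficients, and they have square zero. Hence any product of $r+1$ of the $Q_j$ vanishes.

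The spectrum $Z$ is of this form, with base $B=(BU\times\R P^\infty\times\R P^\infty)^2$. So are $P_j\wedge Z$ and the underlying spectrum of $E_{k,b}$. The spectrum $(E_{k,b})_h$ is a Thom spectrum over $\R P^\infty\times(B\times B)_{hC_2}$. The restriction
$$
H^*\bigl((B\times B)_{hC_2}\bigr)\longrightarrow H^*(B\times B)\oplus H^*(B\times BC_2)
$$
to the fibre and to the diagonal is injective \cite[\S3]{Q}. Both restricted Thom spectra are again of the form considered above, and the lemma follows.
\end{proof}

Let $I$ be the fibre of $S\to H$. For a spectrum $U$ let $U_i=U\wedge I^{\wedge i}$ be its Adams tower, with $U_i=U$ for $i\leq0$. Part $a)$ below extends the theorem of Margolis and Lin that there are no essential maps from $H$ to a finite spectrum \cite{Ma}, \cite{Li}, and it is proved by their method.

\begin{lemma}\label{lem:thin}
Let $U$ be thin.
\begin{enumerate}[a)]
\item $[K,U]_*=0$ for every $H\Z$-module $K$.
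\item Let $x\in\pi_0U$. If the composition $I^{\wedge m}\to S\xrightarrow{x}U$ lifts to $U_{i+m}$, then $x$ lifts to $U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the Steenrod algebra. If $r_{j+1}=0$, then by Milnor's product formula \cite{Mi} left multiplication by $Q_j$ changes $r_{j+1}$ to $1$ in the basis element $\Sq(r_1,r_2,\dots)$. So for a nonzero $y\in\mathcal A$ we have $Q_jy\neq0$ for all large $j$. Repeating this $p$ times shows that $\operatorname{Hom}^*_{\mathcal A}(H^*U,\mathcal A)=0$. Moreover $\mathcal A$ is injective among bounded below graded $\mathcal A$-modules \cite[Chapter 13]{Ma}. Hence the $E_2$-term $\operatorname{Ext}_{\mathcal A}(H^*U,\mathcal A)$ of the Adams spectral sequence for $[H,U]_*$ vanishes.

Let $D_i$ be the image of $[H,U_{i+1}]_*\to[H,U_i]_*$. The derived exact couple shows that all the maps $D_{i+1}\to D_i$ are isomorphisms. The homotopy limit of the $U_i$ is contractible, so $\lim D_i=\lim[H,U_i]_*=0$. Thus every $D_i$ is zero. An $H$-module $K$ is a wedge of suspensions of $H$, and therefore
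\begin{equation}\label{eq:zero}
[K,U_{i+1}]_*\longrightarrow[K,U_i]_*\quad\text{is zero for all }i .
\end{equation}
The case $i=-1$ gives $a)$ for $H$-modules. If $K$ is an $H\Z$-module, then $K/2$ is an $H$-module, and $a)$ follows because $U$ is $2$-complete.

For $b)$, let $C$ be the cofibre of $I^{\wedge m}\to S$. It has a filtration with $m$ quotients, all $H$-modules. So $[C,U]_*=0$, and by \eqref{eq:zero} the map $[C,U_{i+m}]_*\to[C,U_i]_*$ is zero. By assumption the image of $x$ in $U/U_{i+m}$ extends to a map $C\to U/U_{i+m}$. The induced map $C\to U/U_i\to\Sigma U_i$ factors through $\Sigma U_{i+m}$, so it is null. Therefore $C\to U/U_i$ lifts to $U$ and is itself null. Hence $x$ vanishes in $U/U_i$.
\end{proof}

\section*{Appendix 2: proof of Proposition \ref{prop:step}}

We construct a highly connected spectrum $V\to S$ that cannot be distinguished from $S$ by maps to thin spectra, and then approximate it by finite skeleta. The inverse systems of groups below consist of finite groups. So they have no $\lim^1$, and the image of the limit in any term equals the image of some later term.

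\medskip\noindent
{\bf Step 1:} \emph{the spectrum $V$.}

Choose $c\geq0$ so large that
\begin{equation}\label{eq:conn}
\pi_0(S^\sigma\wedge E\wedge NF)_h=0\quad\text{and}\quad\pi_{-1}(U\wedge F)=0
\end{equation}
for every $c$-connective spectrum $F$. Let $V_0\to S$ be the $c$-connected cover. Its cofibre is built from finitely many $H\Z$-modules, so $[V_0,E]=\pi_0E$ by Lemma~\ref{lem:thin}\,$a)$; here we use the underlying spectrum of $E$. Choose a finite skeleton $W_0$ of $V_0$ such that $\pi_0E\to\pi_0(E\wedge DW_0)$ is injective. Then choose $m$ such that no nonzero element of $\pi_0(E\wedge DW_0)$ lifts to $(E\wedge DW_0)_m$. Put
$$
V=V_0\wedge I^{\wedge m},
$$
and let $\beta:V\to S$ be the natural map. The spectrum $V$ has a cell structure whose skeleta are finite and $c$-connective. The cofibres of $\beta$ and of $\beta\wedge\beta$ are built from finitely many $H\Z$-modules.

\medskip\noindent
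{\bf Step 2:} \emph{three limits.}

Let $W$ run over the skeleta of $V$, with the maps $D\beta:S\to DW$.

\begin{claim}\label{claim:limits}
\begin{enumerate}[a)]
\item The map $\pi_0U\to\lim\pi_0(U\wedge DW)$ is an isomorphism.
\item For every thin $C_2$-spectrum $E'$ the map $\pi_0E'_h\to\lim\pi_0(E'\wedge NDW)_h$ is an isomorphism.
\item Let $J_W$ be the image of $\pi_0(E\wedge V\wedge V\wedge DW)$ in $\pi_0(E\wedge DW)$ under $\beta\wedge\beta$. Then $\lim J_W=0$.
\end{enumerate}
\end{claim}

\begin{proof}
Part $a)$ follows from Lemma~\ref{lem:thin}\,$a)$, since the limit is $[V,U]$.

For $b)$ we use the cofibre sequence $(-)_h\to(-)^{hC_2}\to(-)^{tC_2}$ of homotopy orbits, homotopy fixed points and the Tate construction. It is enough to show that each of the last two functors takes the same value on $E'$ as the homotopy limit of its values on the $E'\wedge NDW$.

The underlying spectrum of $\operatorname{holim}(E'\wedge NDW)$ is the function spectrum $F(V\wedge V,E')$, which is equivalent to $E'$ by Lemma~\ref{lem:thin}\,$a)$. Homotopy fixed points commute with homotopy limits, so this settles their case.

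The Tate diagonal \cite[III.1]{NS} gives a natural map $(E')^{tC_2}\wedge B\to(E'\wedge NB)^{tC_2}$. Both sides preserve cofibre sequences in $B$; for the right side this follows from \eqref{eq:K}, since the Tate construction vanishes on induced spectra. The map is an equivalence for $B=S$, and hence for all finite $B$. So the homotopy limit of the Tate spectra is $F(V,(E')^{tC_2})$. There are no essential maps from $H\Z$-modules to $E'_h$ or to $E'$, since both are thin. Hence there are none to $(E')^{hC_2}$, and none to $(E')^{tC_2}$. Thus $F(V,(E')^{tC_2})\simeq(E')^{tC_2}$, which proves $b)$.

An element of $\lim J_W\subset[V,E]$ has the form $x\circ\beta$ with $x\in\pi_0E$. The map $\beta\wedge\beta$ factors through $I^{\wedge2m}$. So $x\circ\beta$ lifts to $E\wedge I^{\wedge 2m}$ on every skeleton, and by finiteness it lifts on all of $V$. Restrict the lift to $W_0\wedge I^{\wedge m}$ and apply Lemma~\ref{lem:thin}\,$b)$ to the thin spectrum $E\wedge DW_0$. We find that the image of $x$ in $\pi_0(E\wedge DW_0)$ lifts to $(E\wedge DW_0)_m$. By the choice of $m$ and $W_0$ we get $x=0$.
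\end{proof}

\noindent
{\bf Step 3:} \emph{the maps $f$ and $g$.}

By Claim~\ref{claim:limits} we can choose skeleta $W_1\subset W_2\subset W_3$ of $V$ such that
\begin{enumerate}[(i)]
\item $\pi_0E'_h\to\pi_0(E'\wedge NDW_1)_h$ is injective for $E'=E$ and for $E'=S^\sigma\wedge E$;
\item the map $J_{W_2}\to J_{W_1}$ is zero;
\item the image of $\pi_0(U\wedge DW_3)\to\pi_0(U\wedge DW_2)$ is the image of $\pi_0U$.
\end{enumerate}
Put $F=W_3^{\wedge p}$. Define $Y$ and $Y'$ as the cofibres of the compositions
$$
F\xrightarrow{\ \beta^{\wedge p}\ }S\xrightarrow{\ D\beta\ }DW_3
\qquad\text{and}\qquad
F\xrightarrow{\ \beta^{\wedge p}\ }S\xrightarrow{\ D\beta\ }DW_2 ,
$$
respectively. (For $p=1$ the first of these imitates the boundary construction of algebraic surgery \cite{Ra}.) Let $f$ be the composition $S\to DW_3\to Y$, and let $g$ be induced by the restriction $DW_3\to DW_2$.

\medskip\noindent
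{\bf Step 4:} \emph{verification.}

The map $f^{\wedge(p+1)}$ factors through $(D\beta)^{\wedge p}\wedge f:S\to DF\wedge Y$. This is adjoint to $f\circ\beta^{\wedge p}:F\to Y$, which is null by the definition of $Y$. This proves $a)$.

Let $\xi\in\pi_0E_h$ be in the kernel of $(gf)_*$, and let $\xi_2$ be its image in $\pi_0(E\wedge NDW_2)_h$. We apply Lemma~\ref{lem:fibre} to $F\to DW_2\to Y'$. By its part $a)$ and \eqref{eq:conn} we have $a\xi_2=0$, so $a\xi=0$ by (i). If $p=2$, then its part $b)$ shows that $\xi_2=\pr(D\beta\wedge y)$ for some $y\in J_{W_2}$. By (ii) the image of $\xi_2$ in $\pi_0(E\wedge NDW_1)_h$ is zero, so $\xi=0$ by (i). This proves $b)$.

Finally, $\pi_0(U\wedge DW_3)\to\pi_0(U\wedge Y)$ is surjective by \eqref{eq:conn}. Together with (iii) this proves $c)$. \qed

\end{document}
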